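# The relativistic Landau equation does not blow up

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the spatially homogeneous relativistic Landau equation with Coulomb interaction has a unique global smooth solution for every nonnegative Schwartz initial datum, with no assumption of size or symmetry. More generally, every finite-energy measure whose velocities are not collinear generates a global solution that is classical for $t>0$, conserves energy, and converges to the Jüttner equilibrium. The Fisher information is not monotone for this equation. We bound a weighted version of it, uniformly in time, by applying the Guillen–Silvestre argument with frozen coefficients to close collisions and absorbing the errors into the diffusion produced by distant collisions.

## 1. Introduction

For a momentum $p\in\mathbb R^3$, let $\langle p\rangle=\sqrt{1+|p|^2}$ be the energy and $v(p)=p/\langle p\rangle$ the velocity. A star denotes evaluation at a second momentum $q$. The relativistic Landau equation of Beliaev and Budker [BB] is
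$$
\partial_tf=\operatorname{div}_p\int_{\mathbb R^3}\Phi(p,q)\,(f_*\nabla f-f\nabla f_*)\,dq .\tag{1}
$$
With $\gamma=\langle p\rangle\langle q\rangle-p\cdot q\ge1$, the kernel is $\Phi=\Lambda S$, where
$$
\Lambda=\frac{\gamma^2}{\langle p\rangle\langle q\rangle(\gamma^2-1)^{3/2}},\qquad
S=(\gamma^2-1)\mathrm{Id}-p\otimes p-q\otimes q+\gamma(p\otimes q+q\otimes p).
$$
We read (1) as
$$
\partial_tf=\operatorname{div}\big(a[f]\nabla f-b[f]f\big),\qquad a[f]=\int\Phi f_*\,dq,\quad b[f]=-\int(\operatorname{div}_q\Phi)f_*\,dq .
$$
By rescaling time, we normalize the mass to $1$.

### Previous results

For the classical Boltzmann and Landau equations with hard potentials, Alonso, Bagland and Lods [ABL] bounded the Fisher information uniformly in time. Guillen and Silvestre [GS] proved that it decreases along the classical Landau equation, and so excluded blow-up in the Coulomb case. Imbert, Silvestre and Villani [ISV] did the same for the Boltzmann equation. Instantaneous bounds on the Fisher information for the classical Landau–Coulomb equation are due to Ji [J] and to Desvillettes, Golding, Gualdani and Loher [DGGL]. Xu [X] obtained a weighted bound that depends only on mass, energy and entropy.

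For the relativistic equation, the best previous results are the following.

* Global classical solutions exist near equilibrium (Strain and Guo [SG]).
* Global *weak* solutions exist for data with finite entropy and a moment of order larger than $1$ (Strain and Tasković [ST]).
* Weak solutions are unique *if* $\langle p\rangle^7f\in L^1_tL^\infty_p$ (Strain and Wang [SW]).
* *Conditional* regularity and decay estimates hold, also in the inhomogeneous case (Henderson, Snelson, Tarfulea and Tasković [HSTT]).

To my knowledge, it has remained open whether large solutions of (1) can blow up.

### New results

**Theorem 1.** *For every probability density $f_0$ in the Schwartz space $\mathcal S(\mathbb R^3)$, equation (1) has a unique nonnegative solution $f\in C^1([0,\infty);\mathcal S)$ with $f(0)=f_0$.*

**Theorem 2.** *Let $\mu$ be a probability measure with $\int\langle p\rangle\,d\mu<\infty$ whose image under $v$ is not carried by a straight line. (Any probability density with finite energy qualifies.) Then (1) has a solution $f\ge0$ on $(0,\infty)\times\mathbb R^3$, with $\nabla^kf$ and $\partial_t\nabla^kf$ continuous for all $k$, such that $f(t)\rightharpoonup\mu$ as $t\to0$. It has the following properties.*

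*(a) Mass, momentum and energy equal those of $\mu$. The entropy $\mathcal H(f)=\int f\log f$ is finite and nonincreasing for $t>0$.*

*(b) There are absolute exponents $N$ and $n_k$ such that, for all $t,\tau>0$,*
$$
\int\langle p\rangle^{-N}|\nabla\sqrt{f(t)}|^2\le C_\mu\Big(1+\frac1t\Big),\qquad \sup_{t\ge\tau}|\nabla^kf(t,p)|\le C_{\mu,k,\tau}\langle p\rangle^{n_k}.
$$

*(c) As $t\to\infty$, $f(t)$ converges in $L^1(\langle p\rangle dp)$ and in $C^\infty_{\rm loc}$ to the Jüttner distribution $f_\infty=Ce^{\alpha\cdot p-\beta\langle p\rangle}$ with the same mass, momentum and energy.*

*The solution of Theorem 1 also has properties (a)–(c).*

We do not claim uniqueness for rough data, or a rate in (c).

### Method

The proof in [GS] uses the fact that classical collisions act on pairs of velocities by isometries. This fails for (1). In fact neither the Euclidean Fisher information nor the one built from the Lorentz-invariant metric is monotone (Section 8).

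Near the diagonal, however, $\Phi$ is to leading order the classical Coulomb kernel of the hyperbolic metric, whose inverse matrix is
$$
G(p)=\mathrm{Id}+p\otimes p .
$$
We freeze $G$ at the midpoint of each close pair. The Guillen–Silvestre argument applies at each fixed midpoint, with room to spare. We show that this room controls the most singular errors, including the one caused by the variation of the kernel's null direction. The remaining errors gain a factor $|p-q|$, and distant collisions absorb them.

The use of the logarithmic Hessian as a coercive term appears in [J]. A related near/far splitting, with Hardy's inequality, is used in [X] to handle a scalar weight for the classical kernel.

Below, $\chi_0:[0,\infty)\to[0,1]$ is a fixed smooth function equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Repeated indices are summed.

## 2. The kernel

Put $x=(p+q)/2$, $z=p-q$ and $E=\langle p\rangle+\langle q\rangle$. Define
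$$
r=\big(G(x)^{-1}z\cdot z\big)^{1/2},\qquad \Phi_0(x,z)=\frac{r^2G(x)-z\otimes z}{\langle x\rangle^2\,r^3}.
$$
Since $G^{-1}=\mathrm{Id}-v\otimes v$, we have $r\le|z|\le\langle x\rangle r$.

**Lemma 3.** *The kernel satisfies $\Phi(p,q)=\Phi(q,p)$ and the following.*

*(i) $\Phi(v-v_*)=0$, and $\Phi e\cdot e\ge|e\times(v-v_*)|^2/(8\langle q\rangle^2)$ for all $e\in\mathbb R^3$.*

*(ii) $\Phi v\cdot v\le2\gamma/\sqrt{\gamma^2-1}$ and $(\langle p\rangle-\langle q\rangle)^2\le2(\gamma-1)\langle p\rangle\langle q\rangle$. In particular $\gamma\ge\langle p\rangle/(2\langle q\rangle)$.*

*(iii) If $|z|\ge\frac12$, then $|\nabla^j_{p,q}\Phi|\le C_j\min(\langle p\rangle,\langle q\rangle)^{n_j}$.*

*(iv) If $0<|z|\le1$, then*
$$
|\nabla_x^i\nabla_z^j\Phi|+|\nabla_x^i\nabla_z^j\Phi_0|\le C_{ij}\langle x\rangle^{n_{ij}}|z|^{-1-j},
$$
$$
|\Phi-\Phi_0|+|z|\,|\nabla_{x,z}(\Phi-\Phi_0)|\le C\langle x\rangle^n|z|.
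$$

*Proof.* Let $P=(\langle p\rangle,p)$ and $Q=(\langle q\rangle,q)$ in Minkowski space, with metric $g=\operatorname{diag}(-1,1,1,1)$. Let $\bar e_i=(e_i^0,e_i)$, $i=1,2$, be an orthonormal basis of the spacelike plane $\{P,Q\}^\perp$. Inverting the Gram matrix of $P,Q$ gives
$$
(\gamma^2-1)\sum_i\bar e_i\otimes\bar e_i=(\gamma^2-1)g-P\otimes P-Q\otimes Q+\gamma(P\otimes Q+Q\otimes P).
$$
Hence $S=(\gamma^2-1)\sum e_i\otimes e_i$. Orthogonality to $P$ and $Q$ means $e_i^0=e_i\cdot v=e_i\cdot v_*$. The $00$ entry of the identity therefore reads
$$
0\le Sv\cdot v=2(\gamma-1)\langle p\rangle\langle q\rangle-(\langle p\rangle-\langle q\rangle)^2-(\gamma^2-1),
$$
which gives (ii).

The vectors $e_1,e_2$ form a basis of $(v-v_*)^\perp$ that is orthonormal for the quadratic form $|u|^2-(u\cdot v)^2\le|u|^2$. So $\sum e_i\otimes e_i$ dominates the Euclidean projection onto that plane. Since $|v-v_*|\le2$ and $\Lambda(\gamma^2-1)\ge\gamma/(\langle p\rangle\langle q\rangle)\ge1/(2\langle q\rangle^2)$, we get (i).

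Next set $y=2x/E$ and $\ell^2=2(\gamma-1)$. Direct computation gives
$$
\ell^2=|z|^2-(y\cdot z)^2,\qquad 1-|y|^2=\frac{2+2\gamma}{E^2},\qquad \gamma^2-1=\ell^2\Big(1+\frac{\ell^2}4\Big),\tag{2}
$$
$$
S=\ell^2G(x)-z\otimes z+\frac{\ell^2}4\big(\ell^2\mathrm{Id}-z\otimes z\big).\tag{3}
$$

For (iii), assume $\langle q\rangle\le\langle p\rangle$. Then $E\le5\langle q\rangle|z|$, so (2) gives $\gamma-1\ge\gamma|z|^2/E^2\ge\langle p\rangle/(50\langle q\rangle^3)$. Write
$$
\Phi=\frac1{\langle q\rangle}\Big(\frac\gamma{\langle p\rangle}\Big)^2\Big(\frac{\gamma^2-1}{\langle p\rangle^2}\Big)^{-3/2}\frac S{\langle p\rangle^2}.
$$
The last three fractions are polynomials in $1/\langle p\rangle$, $v(p)$, $q$ and $\langle q\rangle$. The one raised to the power $-3/2$ is at least $c\langle q\rangle^{-6}$. This proves (iii).

For (iv), write $z=s\omega$ with $|s|\le1$ and $|\omega|=1$. By (2), $\ell^2/s^2=1-(y\cdot\omega)^2\ge4/E^2$. By (2) and (3), $\Psi(x,s,\omega)=|s|\Phi$ therefore extends smoothly across $s=0$, and each of its derivatives is polynomially bounded in $x$. Moreover $\Psi(x,0,\omega)=|s|\Phi_0$, and $\Psi$ is even in $s$ by the symmetry $p\leftrightarrow q$. Taylor's formula gives $\Phi-\Phi_0=|z|\Psi_1(x,|z|,z/|z|)$, where $\Psi_1$ is smooth with polynomially bounded derivatives. This proves (iv). ∎

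Let $\kappa$ stand for any of $a$, $\nabla a$, $b$. Split the integral defining $\kappa[g]$ with $\chi_0(|z|)$, and use $z$ as the integration variable in the singular part. Lemma 3 gives
$$
|\nabla^k\kappa[g](p)|\le C_k\int\min(\langle p\rangle,\langle q\rangle)^{n_k}|g(q)|\,dq+C_k\langle p\rangle^{n_k}\sum_{j\le k}\int_{|z|\le1}\frac{|\nabla^jg(p-z)|}{|z|^2}\,dz .\tag{4}
$$
Since $|z|^{-2}\mathbf 1_{|z|\le1}\in L^{4/3}$, convolution with it maps $L^4$ to $L^\infty$ and $L^2$ to $L^4$.

For a probability measure $g$, define
$$
\nu(g)=\min_{|y|\le1,\ |e|=1}\int\frac{|e\times(v(q)-y)|^2}{\langle q\rangle^2}\,g(dq).\tag{5}
$$
Then $\nu(g)>0$ exactly when the velocities of $g$ are not collinear. By Lemma 3(i), $a[g]\ge\frac18\nu(g)\mathrm{Id}$.

The integrands in (5) form a compact subset of $C_0(\mathbb R^3)$, so $\nu$ is weakly continuous. Probability densities with bounded energy and entropy form a relatively weakly compact subset of $L^1$. Consequently
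$$
\nu\ \text{has a positive lower bound on every set of probability densities with bounded energy and entropy.}\tag{6}
$$

## 3. The Fisher information estimate

Call a probability density *regular* if it equals $e^{-\langle p\rangle}u$ with $u\in C_b^\infty$ and $\inf u>0$. A *regular solution* on $[0,T]$ is a solution of this form with $u\in C^1([0,T];C_b^\infty)$. We write
$$
\xi=\nabla\log f,\qquad H=\nabla^2\log f,\qquad\Theta=1+|H|+|\xi|^2,\qquad F=ff_* .
$$
For a regular solution, $\xi$ and all its derivatives are bounded and $f$ decays exponentially. This justifies the integrations by parts below. No constant will depend on these qualitative bounds.

Let $w=\langle p\rangle^{-N}$ and $W=wG$. Set
$$
J(f)=\int f\,W\xi\cdot\xi\,dp,\qquad K(f)=\int wf\,\Theta^2\,dp .
$$

**Proposition 4.** *There is an absolute exponent $N$ with the following property. If $f$ is a regular solution on $[0,T]$ with $\nu(f(t))\ge\nu_0>0$, then*
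$$
\frac{d}{dt}J(f)+cK(f)\le C,\qquad J(f(t))\le C\Big(1+\frac1t\Big),
$$
*where $c,C>0$ depend only on $\nu_0$.*

We need the spherical inequality of [GS]. A constant weaker than theirs suffices, and it has a short proof. Let $X_j=(e_j\times\sigma)\cdot\nabla$ be the rotation fields on $\mathbb S^2$, where $(e_j)$ is now the standard basis. They commute with $\Delta_\sigma=\sum X_j^2$, and $\sum(X_j\psi)^2=|\nabla_\sigma\psi|^2$.

**Lemma 5.** *If $F$ is smooth, positive and even on $\mathbb S^2$, then*
$$
\sum_j\int F|\nabla_\sigma X_j\log F|^2\ge\frac{18}5\sum_j\int F(X_j\log F)^2 .
$$

*Proof.* Put $u=\sqrt F$, $\ I=\sum_j\int u^2|\nabla X_j\log u|^2$, $\ \alpha=\int(\Delta u)^2$ and $\beta=\int|\nabla u|^2\Delta u/u$. Apply the identity
$$
\int u^2|\nabla(\psi/u)|^2=\int\big(|\nabla\psi|^2+\psi^2\Delta u/u\big)
$$
to $\psi=X_ju$ and sum over $j$. This gives $I=\alpha+\beta$. By Cauchy–Schwarz on the diagonal of the matrix $(X_iX_j\log u)$,
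$$
3I\ge\int u^2(\Delta\log u)^2=\int\big(\Delta u-|\nabla u|^2/u\big)^2\ge\alpha-2\beta .
$$
Hence $5I\ge3\alpha$. The first nonzero eigenvalue of $-\Delta$ on even functions is $6$, so $\alpha\ge6\int|\nabla u|^2$. ∎

*Proof of Proposition 4.* Let $N,L\ge1$ and $0<\delta\le\frac12$, with $\delta^2\le\nu_0/2$, be parameters. Define
$$
\varepsilon(x)=\delta\langle x\rangle^{-L},\qquad\chi=\chi_0\big(r/\varepsilon(x)\big).
$$
On the support of $\chi$ we have $|z|\le\delta$.

In this proof, $A\preceq B$ and $A=O(B)$ mean $|A|\le C\langle p\rangle^nB$, where **$n$ is absolute**, and $C$ may depend on $N$ and $L$ but not on $\delta$ or $f$. For example, $\nabla W\preceq w$. Also $\nabla^j\chi\preceq\varepsilon^{-j}$ for $j=1,2$, and these derivatives are supported where $\varepsilon/2\le r\le\varepsilon$. When $|z|\le2$, each of the weights $\langle\cdot\rangle$, $w$, $\varepsilon$ takes comparable values at $p$, $q$ and $x$.

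**Step 1: the derivative of $J$.** Equation (1) reads $\partial_tf=\operatorname{div}(fV)$, where
$$
V=\int Uf_*\,dq,\qquad U=\Phi\,(\xi-\xi_*).
$$
Thus $\partial_t\xi_k=f^{-1}\operatorname{div}(f\partial_kV)+V_iH_{ik}$. Differentiate $J$ and integrate by parts. The two terms containing $V_iH_{ik}$ cancel, and we obtain
$$
-\frac{dJ}{dt}=\mathcal B[V]:=\int f\Big[2\,\partial_kV_i\,\partial_i(W_{kl}\xi_l)+V_i\,\partial_iW_{kl}\,\xi_k\xi_l\Big]dp .
$$
This is linear in $V$. We split $V=V^{\rm near}+V^{\rm far}$, with $V^{\rm near}=\int\chi Uf_*\,dq$. Several errors will be bounded by a constant times
$$
\mathcal R=\int\langle p\rangle^n\varepsilon^{-3}\,wf\,\Theta^{3/2}\,dp .
$$

**Step 2: distant collisions.** We have $V^{\rm far}=\tilde a\xi-\tilde b$, where
$$
\tilde a=\int(1-\chi)\Phi f_*\,dq,\qquad\tilde b=-\int\operatorname{div}_q\big((1-\chi)\Phi\big)f_*\,dq .
$$
By Lemma 3(iii) and (iv), $\tilde a$, $\tilde b$ and their first derivatives are $O(\varepsilon^{-3})$. On the support of $\chi$ we have $|v-v_*|\le|z|\le\delta$. Hence Lemma 3(i) gives $\tilde a\ge\frac18(\nu_0-\delta^2)\mathrm{Id}\ge\frac{\nu_0}{16}\mathrm{Id}$.

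The only term of $\mathcal B[V^{\rm far}]$ that is quadratic in $H$ is $2\int f\operatorname{tr}(\tilde aHWH)$. All other integrands are $O(\varepsilon^{-3}wf\Theta^{3/2})$. Since $W\ge w\,\mathrm{Id}$,
$$
\mathcal B[V^{\rm far}]\ge\frac{\nu_0}8\int wf|H|^2-C\mathcal R .\tag{7}
$$

**Step 3: freezing the coefficients.** Near the diagonal, $U$ is locally bounded and $\nabla_pU$ has a singularity of order at most $|z|^{-1}$. So we may differentiate $V^{\rm near}$ under the integral. The term containing $\nabla\chi$ has integrand $O(\varepsilon^{-2}wF(\Theta+\Theta_*)^{3/2})$, supported in $|z|\le1$. Therefore
$$
\mathcal B[V^{\rm near}]\ge\iint\chi F\,\mathcal I\,dp\,dq-C\mathcal R,\qquad
\mathcal I=2\,\partial_{p_k}U_i\,\partial_i(W_{kl}\xi_l)+U_i\,\partial_iW_{kl}\,\xi_k\xi_l .\tag{8}
$$

Fix $x$, let $\Gamma=G(x)^{1/2}$, and use the variable $\zeta=\Gamma^{-1}z$. Then $r=|\zeta|$ and $dp\,dq=\langle x\rangle\,dx\,d\zeta$. Moreover
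$$
\Phi_0=\langle x\rangle^{-2}\Gamma A\Gamma,\qquad A=\frac\Pi r,\qquad\Pi=\mathrm{Id}-\frac{\zeta\otimes\zeta}{r^2}.
$$
Define
$$
\eta=\Gamma(\xi-\xi_*),\qquad P=\tfrac12\Gamma(H+H_*)\Gamma,\qquad Q=\tfrac12\Gamma(H-H_*)\Gamma,\qquad Y=\zeta\times\eta .
$$
Then $\eta=2\nabla_\zeta\log F$, $\ P=\nabla_\zeta\eta$, $\ |Y|=r|\Pi\eta|$ and $A\eta=r^{-3}\,Y\times\zeta$. We measure good terms by $\mathcal C$ and errors by $\Xi$, where
$$
\mathcal C=r^{-3}|\nabla_\zeta Y|^2+r^{-5}|Y|^2+r^{-1}|\Pi Q|^2,\qquad\Xi=\Theta+\Theta_*+\frac{|\xi|+|\xi_*|}r .
$$
The function $\mathcal C$ is integrable at $\zeta=0$, because $Y$ is smooth and vanishes there to second order. With $\mathsf T_{ik}=\partial_{\zeta_k}(A\eta)_i+(AQ)_{ik}$, we have
$$
|A\eta|\le r^{1/2}\mathcal C^{1/2},\qquad|\mathsf T|\le Cr^{-1/2}\mathcal C^{1/2}.\tag{9}
$$

Since $\partial_p=\partial_z+\frac12\partial_x$, Lemma 3(iv) gives
$$
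\begin{aligned}
\partial_{p_k}U_i&=\langle x\rangle^{-2}(\Gamma\mathsf T\Gamma^{-1})_{ik}+\tfrac12\big((\partial_{x_k}\Phi_0)(\xi-\xi_*)\big)_i+O(r\Xi),\\
\partial_i(W_{kl}\xi_l)&=w(x)\,(HG(x))_{ik}+O(wr\Xi),\\
U&=O\big(r^{1/2}\mathcal C^{1/2}+r^2\Xi\big).
\end{aligned}
$$
Here $\partial_x\Phi_0$ is taken at fixed $z$, and the term containing it is $O(\Xi)$. Multiply out, using (9) and $\Gamma H\Gamma=P+Q$. The result is
$$
\mathcal I=w(x)\Big[2\langle x\rangle^{-2}\,\mathsf T:(P+Q)+B^l\eta\cdot(P+Q)e_l+O\big(\mathcal C^{1/2}r^{1/2}\Xi+r\Xi^2\big)\Big],\tag{10}
$$
where $B^l=\Gamma_{lk}\,\Gamma^{-1}(\partial_{x_k}\Phi_0)\Gamma^{-1}=O(1/r)$.

The map $\zeta\mapsto-\zeta$ exchanges $p$ and $q$. Under it, $\chi$, $F$, $A$, $B^l$, $P$ and $\nabla_\zeta(A\eta)$ are even, while $\eta$ and $Q$ are odd. After integration against $\chi F\,d\zeta$, the first two terms in the bracket of (10) may thus be replaced by
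$$
2\langle x\rangle^{-2}\big(\nabla_\zeta(A\eta):P+r^{-1}|\Pi Q|^2\big)+B^l\eta\cdot Qe_l .\tag{11}
$$

The last term of (11) has a null structure. Put $u=\Gamma^{-1}\zeta$. The function $x'\mapsto\Phi_0(x',z)u\cdot u$ is nonnegative and vanishes at $x'=x$, so its gradient vanishes there. This says that $B^l\zeta\cdot\zeta=0$. Hence
$$
B^l\eta\cdot Qe_l\preceq r^{-1}\big(|\Pi\eta||Q|+|\eta||\Pi Q|\big)\preceq\mathcal C^{1/2}r^{1/2}\Xi .\tag{12}
$$

**Step 4: positivity of the frozen term.** In this step all derivatives are in $\zeta$. Let $y=r^{-3}Y$, so that $A\eta=y\times\zeta$. We have $\partial_kY=e_k\times\eta+\zeta\times Pe_k$. Also $\sum_ke_k\times Pe_k=0$, because $P$ is symmetric. Therefore
$$
\nabla(A\eta):P=\partial_ky\cdot(\zeta\times Pe_k)=\nabla y:\nabla Y+\eta\cdot\operatorname{curl}y .
$$
Since $F\eta=2\nabla F$ is curl free,
$$
\int\chi F\,\eta\cdot\operatorname{curl}y\,d\zeta=\int F\,y\cdot(\nabla\chi\times\eta)\,d\zeta .
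$$
There is no boundary term at the origin, because $r|y|$ is bounded. The last integrand is $O(\varepsilon^{-3}F|\eta|^2)$, so its total contribution to (8) is at most $C\mathcal R$ in absolute value.

For the other term,
$$
\nabla y:\nabla Y=r^{-3}|\nabla Y|^2-3r^{-4}Y\cdot\partial_rY\ge\tfrac14r^{-3}|\partial_rY|^2+r^{-5}\big(|\nabla_\sigma Y|^2-3|Y|^2\big).
$$
On each sphere $|\zeta|=r$, the function $F$ is even, $\chi$ is constant, and $Y_j=2X_j\log F$. Lemma 5 gives $\int F|Y|^2\,d\sigma\le\frac5{18}\int F|\nabla_\sigma Y|^2\,d\sigma$. Since $1-\frac{15}{18}\ge\frac18(1+\frac5{18})$, it follows that
$$
\int\chi F\big(\nabla y:\nabla Y+r^{-1}|\Pi Q|^2\big)d\zeta\ge\frac18\int\chi F\,\mathcal C\,d\zeta .\tag{13}
$$

Combine (8) and (10)–(13). By Young's inequality, the good term $\frac14\langle x\rangle^{-2}\mathcal C$ absorbs the errors $O(\mathcal C^{1/2}r^{1/2}\Xi)$ at the cost of $O(r\Xi^2)$. Thus
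$$
\mathcal B[V^{\rm near}]\ge-C\iint\chi F\,\langle p\rangle^nw\,r\,\Xi^2\,dp\,dq-C\mathcal R .\tag{14}
$$

**Step 5: absorption.** On the support of $\chi$ we have $r\le\varepsilon$, so
$$
r\Xi^2\preceq\varepsilon\big(\Theta^2+\Theta_*^2+|z|^{-2}(\Theta+\Theta_*)\big).
$$
Hardy's inequality, applied to a cutoff of $\sqrt f$, gives
$$
\int_{|z|\le1}\frac{f_*}{|z|^2}\,dq\le C\int_{|z|\le2}f_*\Theta_*\,dq .
$$
Now use the symmetry in $p,q$, the inequality $2\Theta\Theta_*\le\Theta^2+\Theta_*^2$, and $\int f=1$. They show that the double integral in (14) is at most $C\int\langle p\rangle^n\varepsilon\,wf\Theta^2$. Together with (7), this yields
$$
\frac{dJ}{dt}+\frac{\nu_0}8\int wf|H|^2\le C\int\langle p\rangle^n\big(\varepsilon\Theta^2+\varepsilon^{-3}\Theta^{3/2}\big)wf .\tag{15}
$$

The exponent $n\ge1$ in (15) does not depend on $N$, $L$ or $\delta$. We now choose $L=n$ and $N=16n$. By Young's inequality,
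$$
\langle p\rangle^n\big(\varepsilon\Theta^2+\varepsilon^{-3}\Theta^{3/2}\big)=\delta\Theta^2+\delta^{-3}\langle p\rangle^{4n}\Theta^{3/2}\le2\delta\Theta^2+\delta^{-15}w^{-1}.
$$
So the right side of (15) is at most $C\delta K+C\delta^{-15}$.

Next, integration by parts gives
$$
\int wf|\xi|^4=-\int f\operatorname{div}(w|\xi|^2\xi)\le C\int wf\big(|\xi|^2|H|+|\xi|^3\big).
$$
By Young's inequality, $K\le C+C\int wf|H|^2$. Choosing $\delta$ small in terms of $\nu_0$ proves $J'+cK\le C$.

Finally, $G\le\langle p\rangle^2\mathrm{Id}$ and $w\langle p\rangle^4\le1$, so $J^2\le K$ by Cauchy–Schwarz. Thus $J'\le C-cJ^2$, which implies $J(f(t))\le C(1+1/t)$. ∎

## 4. Local existence and uniqueness

Let $\|g\|_{k,m}^2=\sum_{j\le k}\|\langle p\rangle^m\nabla^jg\|_2^2$. By (4) and the embedding $H^1\subset L^4$, for $m$ large in terms of $k$,
$$
\|\nabla^k\kappa[g]\|_\infty\le C\|g\|_{k+1,m},\qquad\|\nabla^k\kappa[g]\|_{L^4+L^\infty}\le C\|g\|_{k,m}.\tag{16}
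$$
Fix $m_0\ge3$ such that this holds for $k\le1$ and $m\ge m_0$.

Consider the linear equation
$$
\partial_th=\operatorname{div}(a[g]\nabla h-b[g]h),\qquad a[g]\ge\lambda\,\mathrm{Id},\quad\lambda>0.\tag{17}
$$
Differentiating gives $\partial_t\nabla^kh=\operatorname{div}(a\nabla\nabla^kh+R_k)$, where $R_k$ is a sum of products $\nabla^j\kappa[g]\,\nabla^{k-j}h$ with $0\le j\le k$. For every real $m$, the usual energy estimate is
$$
\frac d{dt}\|\langle p\rangle^m\nabla^kh\|_2^2+\lambda\|\langle p\rangle^m\nabla^{k+1}h\|_2^2\le C_{\lambda,m}\big\|\langle p\rangle^m\big((1+|a|)|\nabla^kh|+|R_k|\big)\big\|_2^2 .\tag{18}
$$

**Lemma 6.** *Let $f_0\in\mathcal S$ be a probability density. There is $T>0$, depending only on an upper bound for $\|f_0\|_{1,m_0}$, such that (1) has a nonnegative solution in $C^1([0,T];\mathcal S)$. Bounded sets of data in $\mathcal S$ give bounded sets of solutions. Such solutions are unique on any time interval. If $f_0$ is regular, the solution is regular.*

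*Proof.* Let $g\in C([0,T];\mathcal S)$ be a curve of probability densities with $\|g\|_{1,m_0}\le B$, where $B\ge2\|f_0\|_{1,m_0}$ is fixed. Its energy and entropy are bounded, so $a[g]\ge\lambda(B)\mathrm{Id}$ by (6). By (16), the coefficients of (17) lie in $C([0,T];C_b^\infty)$. Linear parabolic theory gives a unique solution $h\in C^1([0,T];\mathcal S)$ with $h(0)=f_0$. It is nonnegative and has mass $1$.

By (16) and (18), for every $m$,
$$
\frac d{dt}\|h\|_{1,m}^2\le C_{B,m}\|h\|_{1,m}^2.
$$
For $k\ge2$ and $m$ large, they give
$$
\frac d{dt}\|h\|_{k,m}^2\le C_{B,k,m}\big(\|h\|_{k,m}^2+\|g\|_{k,m}^2\|h\|_{k-1,m}^2\big).
$$
The first inequality gives $\|h\|_{1,m_0}\le B$ if $T=T(B)$ is small. We can therefore iterate the map $g\mapsto h$, starting from $g_0=f_0$. Induction on $k$, with Gronwall's lemma applied to $\max_{i'\le i}\|g_{i'}\|_{k,m}^2$, bounds the iterates $g_i$ in $C([0,T];\mathcal S)$.

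The differences $d_i=\|g_{i+1}-g_i\|_{0,m_0}^2$ then satisfy $d_i'\le C(d_i+d_{i-1})$ and $d_i(0)=0$, again by (16) and the energy estimate. Hence $d_i\le C(Ct)^i/i!$. By interpolation, the iterates converge in $C([0,T];\mathcal S)$ to a solution. The same difference estimate proves uniqueness.

Finally, conjugate (17), with $g=f$, by $e^{\langle p\rangle}$. The result is a uniformly parabolic equation with $C_b^\infty$ coefficients. It preserves $C_b^\infty$ and, by the maximum principle, the positivity of the infimum. Uniqueness for (17) then shows that regular data give regular solutions. ∎

## 5. Higher regularity

**Lemma 7.** *Under the assumptions of Proposition 4, for $0<\tau\le t\le T$,*
$$
|\nabla^kf(t,p)|+|\partial_t\nabla^kf(t,p)|\le C(k,\tau,\nu_0)\langle p\rangle^{n_k}.
$$

*Proof.* In this proof, write $u\in L^s_tX$ if there is an exponent $n$, independent of $f$, with the following property. For every $\tau>0$ and every interval $I\subset[\tau,T]$ of length at most $1$, the norm of $\langle p\rangle^{-n}u$ in $L^s(I;X)$ is bounded in terms of $\tau$ and $\nu_0$. With this convention polynomial factors are harmless. So is the first term of (4), since the mass is $1$.

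Proposition 4 and the bound $|\nabla^2\sqrt f|\le C\sqrt f\,\Theta$ give $\sqrt f\in L^\infty_tH^1\cap L^2_tH^2$. By Sobolev's inequality and Agmon's inequality $\|u\|_\infty^2\le C\|u\|_{H^1}\|u\|_{H^2}$, we get $f\in L^\infty_tL^3\cap L^2_tL^\infty$. It follows that
$$
f\in L^8_tL^4,\qquad\nabla f=2\sqrt f\,\nabla\sqrt f\in L^4_tL^2 .
$$
By (4), $\kappa[f]\in L^8_tL^\infty$ and $\nabla\kappa[f]\in L^4_tL^4$. Hence $(1+|a|)\nabla f$ and $R_1$ belong to $L^2_tL^2$.

Since $f\in L^2_tH^1$, every interval of length $\tau/2$ in $[\tau/2,T]$ contains a time at which the weighted $H^1$ norm is controlled. Integrate (18), with $m$ sufficiently negative, from such a time. This gives $f\in L^\infty_tH^1\cap L^2_tH^2$.

Suppose now that $k\ge2$ and $f\in L^\infty_tH^{k-1}\cap L^2_tH^k$. By (4), the factors of the products in $R_k$ satisfy:

* for $j=0$: $\ \kappa\in L^\infty_tL^\infty$ and $\nabla^kf\in L^2_tL^2$;
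* for $0<j<k$: $\ \nabla^j\kappa\in L^2_tL^\infty$ and $\nabla^{k-j}f\in L^\infty_tL^2$;
* for $j=k$: $\ \nabla^k\kappa\in L^2_tL^4$ and $f\in L^\infty_tL^4$.

So (18) gives $f\in L^\infty_tH^k\cap L^2_tH^{k+1}$ as before. Sobolev embedding, (4) and the equation finish the proof. ∎

## 6. Moments

Regular solutions satisfy
$$
\frac d{dt}\int f\varphi=-\frac12\iint F\,\Phi(\xi-\xi_*)\cdot(\nabla\varphi-\nabla\varphi_*).\tag{19}
$$
They therefore conserve mass, momentum and energy, and
$$
\frac d{dt}\mathcal H(f)=-D(f),\qquad D(f)=\frac12\iint_{F>0}F\,\Phi(\xi-\xi_*)\cdot(\xi-\xi_*).
$$
Jensen's inequality gives $\mathcal H(f)\ge-C-\int\langle p\rangle f$. So the integral of $D$ over any time interval is bounded in terms of the energy and the entropy at its left endpoint.

We use the identity $\operatorname{div}_p\Phi=2\Lambda(\gamma q-p)$ for $p\ne q$ (see [SG] or [ST, §2]). It shows that the right side of (19) equals $\frac12\iint F\mathcal L\varphi$, where
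$$
\mathcal L\varphi=\Phi:(\nabla^2\varphi+\nabla^2\varphi_*)-2(\gamma+1)\Lambda\,z\cdot(\nabla\varphi-\nabla\varphi_*).\tag{20}
$$

For $1\le R\le\infty$, put
$$
m=\min(\langle p\rangle,R),\qquad M_k=\int fm^k,\qquad\varphi_{k,R}(p)=\int_0^{\langle p\rangle}\min(s,R)^k\,ds .
$$
Note that $\langle p\rangle m^k/(k+1)\le\varphi_{k,R}\le\langle p\rangle m^k$.

**Lemma 8.** *For a regular solution with energy at most $\mathcal E$, and $k\ge2$,*
$$
\frac d{dt}\int f\varphi_{k,R}\le-cM_k+CM_{k-1}+C(DM_kM_{k-1})^{1/2},
$$
*where $c,C>0$ depend only on $k$ and $\mathcal E$.*

*Proof.* Write $\varphi=\varphi_{k,R}=\psi(\langle p\rangle)$ and $\theta=\Phi v\cdot v=\Phi v_*\cdot v_*$. The proof of Lemma 3 shows that $S:(\mathrm{Id}-v\otimes v)=2(\gamma^2-1)$. Also $z\cdot p=\langle p\rangle(\langle p\rangle-\langle q\rangle)+\gamma-1$. So (20) becomes
$$
\mathcal L\varphi=\theta(\psi''+\psi''_*)-2(\gamma+1)\Lambda(\langle p\rangle-\langle q\rangle)(\psi'-\psi'_*).\tag{21}
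$$
Let $s=\sqrt{\gamma^2-1}$. By Lemma 3(ii), $\theta\le2+2/s$ and $|\langle p\rangle-\langle q\rangle|\le sE$. Moreover $\langle p\rangle$ and $\langle q\rangle$ are comparable when $s\le1$.

Following the idea of [V], we control the singular region by the entropy dissipation. Let $\omega=\chi_0(sE)$. The vectors $(\nabla_p-\nabla_q)\gamma$ and $(\nabla_p-\nabla_q)E$ are parallel to $v-v_*$, so $\Phi(\nabla_p-\nabla_q)\omega=0$. Split (19) with $\omega$. Integrating by parts in one piece and using Cauchy–Schwarz in the other gives
$$
\frac d{dt}\int f\varphi\le\frac12\iint(1-\omega)F\mathcal L\varphi+D^{1/2}\Big(\iint\omega F\theta(\psi'-\psi'_*)^2\Big)^{1/2}.
$$

On the support of $\omega$ we have $s\le1/E$. If in addition $\psi'\ne\psi'_*$, then $E$, $m$ and $m_*$ are comparable. Hence $\theta(\psi'-\psi'_*)^2\le CsE^{2k}\le Cm^km_*^{k-1}$. This gives the last term in the lemma.

On the support of $1-\omega$ we have $\theta\le C\min(\langle p\rangle,\langle q\rangle)$. So the first term of (21) contributes at most $C\mathcal EM_{k-1}$.

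The second term of (21), with its sign, is nonpositive everywhere, and $(\gamma+1)\Lambda\ge1/(\langle p\rangle\langle q\rangle)$. Keep only the region $\langle q\rangle\le2\mathcal E$, $\langle p\rangle\ge8\mathcal E$. There $\gamma\ge2$, so $\omega=0$. Since $\{\langle q\rangle\le2\mathcal E\}$ carries mass at least $\frac12$, the contribution is at most $-cM_k+C$. As $M_{k-1}\ge1$, the lemma follows. ∎

## 7. Proofs of the theorems

### Proof of Theorem 1

First let $f_0$ be regular, and let $f$ be the maximal regular solution given by Lemma 6. Its energy is constant and its entropy decreases. By (6), $\nu(f(t))$ is bounded below, so Lemma 7 applies.

Lemma 8 with $R=\infty$ gives $M_{k+1}'\le C(1+D)M_{k+1}$. Thus all moments are bounded on bounded time intervals. On unit balls $B$ we have the interpolation inequality
$$
\|f\|_{C^k(B)}\le C\|f\|_{L^1(B)}^{1/(k+4)}\|f\|_{C^{k+1}(B)}^{(k+3)/(k+4)} .
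$$
The first factor decays faster than any power of the distance from $B$ to the origin, and the second grows at most polynomially. Hence every Schwartz seminorm of $f(t)$ is bounded for $\tau\le t\le T$, as long as the solution exists. The bounds depend only on $\tau$, $T$, and upper bounds for the entropy and the moments of $f_0$. By Lemma 6, $f$ is global.

For a general $f_0\in\mathcal S$, normalize $\chi_0(|p|/j)f_0+j^{-1}e^{-\langle p\rangle}$ to have mass $1$. These data are regular and converge to $f_0$ in $\mathcal S$. Their solutions are bounded in $C([0,T_0];\mathcal S)$ for some $T_0>0$ by Lemma 6. They are bounded in $C([T_0,T];\mathcal S)$ for every $T$ by the preceding paragraph. The equation bounds their time derivatives. By Arzelà–Ascoli, a subsequence converges to a global solution. Uniqueness is part of Lemma 6. ∎

### Proof of Theorem 2

Choose regular densities $f_0^j\rightharpoonup\mu$ whose energies converge to that of $\mu$. For Schwartz data, use the sequence above. Let $f^j$ be the corresponding global regular solutions. All constants below are independent of $j$, for $j$ large.

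**Step 1: nondegeneracy persists.** Let $\nu_0=\nu(\mu)/2$. Choose a finite $(\nu_0/4)$-net $\{\varphi_i\}\subset C_c^\infty$, in the uniform norm, for the integrands in (5). If a probability measure $g$ satisfies $|\int\varphi_i\,d(g-\mu)|\le\nu_0/4$ for all $i$, then $\nu(g)\ge\frac54\nu_0$.

For $\varphi\in C_c^\infty$, Lemma 3 gives $|\mathcal L\varphi|\le C+C|z|^{-1}\mathbf 1_{|p|,|q|\le C}$. By Cauchy–Schwarz, Hardy's inequality and Proposition 4,
$$
\Big|\frac d{dt}\int f^j\varphi\Big|\le C_\varphi\big(1+J(f^j)\big)^{1/2}\le C_\varphi(1+t^{-1/2})\tag{22}
$$
for as long as $\nu(f^j)\ge\nu_0$. The right side is integrable at $t=0$. A continuity argument therefore gives $\nu(f^j(t))\ge\nu_0$ on a fixed interval $[0,t_0]$.

By Jensen's inequality, and Sobolev's inequality for $\sqrt{wf}$,
$$
\mathcal H(f)\le\frac12\log\int w^3f^3+\frac{3N}2\int f\log\langle p\rangle\le C+\frac32\log(1+J(f)).\tag{23}
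$$
So the entropies at time $t_0$ are bounded. By (6), $\nu(f^j(t))$ is bounded below for $t\ge t_0$ as well. Thus Proposition 4 and Lemma 7 hold for all $t>0$, uniformly in $j$. From (23) we also get
$$
\int_t^\infty D(f^j)\le C\log(2+1/t).\tag{24}
$$
Applying Cauchy–Schwarz on dyadic intervals and summing gives $\int_0^TD(f^j)^{1/2}\,dt\le C_T$.

**Step 2: passage to the limit.** Write $\varphi_R=\varphi_{2,R}$. Since $M_1\le\mathcal E$ and $M_2\le R\mathcal E$, Lemma 8 gives, for $t\le T$,
$$
\int_{\langle p\rangle>R}\langle p\rangle f^j(t)\le\frac3{R^2}\int f^j(t)\varphi_R\le\frac3{R^2}\int f^j_0\varphi_R+C_TR^{-3/2}.\tag{25}
$$
The right side tends to $0$ as $R\to\infty$, uniformly in $j$, because $\langle p\rangle$ is uniformly integrable with respect to the $f_0^j$.

By Lemma 7, a subsequence converges to some $f$, locally uniformly on $(0,\infty)\times\mathbb R^3$ together with all $p$-derivatives. By (25), it also converges in $L^1(\langle p\rangle dp)$, locally uniformly in $t>0$. By (4), the coefficients and their $p$-derivatives converge locally uniformly. So $f$ solves (1), has the stated regularity, conserves mass, momentum and energy, and satisfies (b). By (22) and the energy bound, $f(t)\rightharpoonup\mu$ as $t\to0$.

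For $t\ge\tau$, all the $f^j(t)$ and $f(t)$ lie in a set $\mathcal K$ of probability densities defined by an energy bound and by bounds $|\nabla^kg|\le C_k\langle p\rangle^{n_k}$. This set is compact in $C^\infty_{\rm loc}$. On it,
$$
g|\log g|\le C\big(\langle p\rangle^{1/2}g+e^{-\langle p\rangle^{1/2}/2}\big),
$$
so $\mathcal H$ is finite and continuous on $\mathcal K$. This completes the proof of (a). By Fatou's lemma, $D$ is lower semicontinuous on $\mathcal K$.

**Step 3: no energy escapes as $t\to\infty$.** Lemma 8 and Young's inequality give $\frac d{dt}\int f^j\varphi_R+cM_2\le C(1+D)$. Integrate, use (24), and let $j\to\infty$. For $t\ge1$ we obtain
$$
\int f(t)\varphi_R+c\int_1^t\!\!\int fm^2\le\int f(1)\varphi_R+Ct,\qquad\int_1^\infty D(f)\le C .
$$
Let $T_R=R+\int f(1)\varphi_R$. By dominated convergence, $T_R=o(R^2)$ as $R\to\infty$. Averaging over $[T_R,2T_R]$, we find a time $t_R$ in this interval with
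$$
\int f(t_R)\,m^2\le C,\qquad D(f(t_R))\le\frac C{T_R},\qquad\int f(t_R)\varphi_R\le CT_R .
$$
For $1\le R_0\le R$, it follows that
$$
\int_{\langle p\rangle>R_0}\langle p\rangle f(t_R)\le\frac C{R_0}+\frac{CT_R}{R^2}.
$$
Along a sequence $R\to\infty$, $f(t_R)$ therefore converges in $\mathcal K$ to a density $f_\infty$ with the same mass, momentum and energy as $\mu$, and with $D(f_\infty)=0$.

**Step 4: identification of the limit.** Let $\Omega=\{f_\infty>0\}$ and $\xi=\nabla\log f_\infty$. By Lemma 3(i),
$$
\xi(p)-\xi(q)=-\beta(p,q)\,(v(p)-v(q))\qquad\text{for }p\ne q\text{ in }\Omega,
$$
for some scalar $\beta(p,q)$. Summing around three points with noncollinear velocities shows that the three values of $\beta$ agree. Since $v(\Omega)$ is open, any two pairs are linked by a chain of such triples. So $\beta$ is constant, and $\xi=\alpha-\beta v$ on $\Omega$.

On each component of $\Omega$ we thus have $f_\infty=Ce^{\alpha\cdot p-\beta\langle p\rangle}$. By continuity of $f_\infty$, a component has no boundary points. Hence $\Omega=\mathbb R^3$.

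The entropy $\mathcal H(f(t))$ is nonincreasing, and it converges to $\mathcal H(f_\infty)$ along the times $t_R$. By the conservation laws,
$$
\int f(t)\log\frac{f(t)}{f_\infty}=\mathcal H(f(t))-\mathcal H(f_\infty)\longrightarrow0\qquad\text{as }t\to\infty .
$$
Pinsker's inequality gives convergence in $L^1$. Conservation of energy and Scheffé's lemma give convergence in $L^1(\langle p\rangle dp)$. Compactness of $\mathcal K$ gives convergence in $C^\infty_{\rm loc}$. ∎

## 8. Failure of monotonicity

**Corollary 9.** *Neither $\int f|\xi|^2$ nor $\int f\,G\xi\cdot\xi$ is nonincreasing along all regular solutions of (1). This remains true after adding any constant multiple of the entropy.*

*Proof.* Let $f_\infty=Ce^{-\langle p\rangle}$ have mass $1$. Suppose one of these functionals were nonincreasing. By Theorem 2(c), Fatou's lemma and the convergence of the entropy, $f_\infty$ would minimize it among regular densities with the same momentum and energy. Its first variation at $f_\infty$ would then lie in the span of $1$, $p_1,p_2,p_3$ and $\langle p\rangle$.

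The first variation of the entropy lies in this span. Those of the two Fisher informations are, respectively,
$$
4\langle p\rangle^{-1}+\langle p\rangle^{-2}+2\langle p\rangle^{-3}-1\qquad\text{and}\qquad8\langle p\rangle-2\langle p\rangle^{-1}-|p|^2 .
$$
Neither lies in the span, which is a contradiction. ∎
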